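# The Quasi-neutral Limit of the Vlasov–Poisson System with a Plasma Sheath

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the quasi-neutral limit of the Vlasov–Poisson system for ions in a smooth domain of any dimension, bounded by an absorbing wall at a prescribed potential. Suppose that the plasma flows toward the wall and is Penrose stable, and that the potential drop at the wall is below a threshold independent of the Debye length $\varepsilon$. We prove that the solution exists on a time interval independent of $\varepsilon$. It consists of a quasi-neutral core and a stationary kinetic sheath, and the remainder in the layer is $O(\varepsilon)$ at positive times. The initial data contain no layer, so the sheath is created by the dynamics. The kinetic Bohm criterion is not assumed; it follows from the Penrose condition.

*Keywords:* Vlasov–Poisson system, quasi-neutral limit, boundary layer, Bohm criterion, Penrose condition.

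*2020 Mathematics Subject Classification:* 35Q83, 35B25, 82D10.

## 1 Introduction

Our aim is to derive the two-scale description of a bounded plasma from the time-dependent kinetic equations. In this description the plasma is neutral except in a *sheath*, a layer along the wall whose width is the Debye length. See [3, 19] for the physics.

Let $\Omega\subset\mathbb T^d$, $d\ge1$, be a domain with smooth nonempty boundary and outer normal $\nu$. A slab and a rescaled bounded domain are examples. We study
$$\partial_tf+\xi\cdot\nabla_xf+\nabla_x\phi\cdot\nabla_\xi f=0,\qquad \varepsilon^2\Delta\phi=\int_{\mathbb R^d}f\,d\xi-n_e(\phi),\tag{1.1}$$
for $t>0$, $x\in\Omega$, $\xi\in\mathbb R^d$, with the conditions
$$f|_{t=0}=f_0,\qquad f=0\ \text{ for }x\in\partial\Omega,\ \xi\cdot\nu<0,\qquad \phi=\phi_b\ \text{ on }\partial\Omega.\tag{1.2}$$
Here $f$ is the ion distribution, $-\phi$ is the potential, and $\varepsilon\in(0,1]$ is the Debye length. The electron density $n_e$ is smooth, with $n_e'<0$. The usual choices are $e^{-\phi}$ and its linearization $1-\phi$.

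Setting $\varepsilon=0$ gives the quasi-neutral system
$$\partial_tF+\xi\cdot\nabla_xF+\nabla_x\Phi\cdot\nabla_\xi F=0,\qquad n_e(\Phi)=\int F\,d\xi.\tag{1.3}$$
The density now determines $\Phi$, so the condition $\phi=\phi_b$ is lost and a layer must restore it.

Suzuki and Takayama [20] classified the stationary planar layers. They integrated the Vlasov equation along characteristics and reduced the problem to a first-order equation for the potential. At an absorbing, attractive wall, a monotone layer can exist only if all ions at its edge move toward the wall and satisfy the kinetic Bohm criterion
$$\int(\xi\cdot\nu)^{-2}F\,d\xi\le-n_e'(\Phi).\tag{1.4}$$
The question treated here is whether solutions of (1.1)–(1.2) converge, as $\varepsilon\to0$, to a solution of (1.3) bordered by these layers.

We recall the related results. For the Euler–Poisson system, Gérard-Varet, Han-Kwan and Rousset [5, 6] justified the limit with layers of small amplitude. For the kinetic system without a sheath, the limit is known for analytic data [9, 12] and for cold ions [10]. Han-Kwan and Rousset [13] proved it on the torus for Penrose stable Sobolev data, and it can fail for unstable data [11]. See [14] for a recent survey.

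With a wall, Jung, Kwon, Suzuki and Takayama [15] constructed approximate solutions of the kinetic problem in a half-space. At fixed Debye length, stability of stationary planar sheaths was proved by Suzuki, Takayama and Zhang [21] and by Badsi [1], and well-posedness of a plasma–wall model was studied in [2]. To our knowledge, convergence of exact kinetic solutions in the presence of a sheath has not been proved in any dimension.

The difficulty is that (1.3) loses a derivative, while the layer carries a force of order $1/\varepsilon$. We separate these two effects. We compare the solution with a wall-free solution having the *same* $\varepsilon$, to which we attach the layer given by the reduction of [20]. The remainder is measured with an exponential weight that decreases along ion trajectories, and in this norm no derivative is lost. A blow-up argument then reduces the estimate to two Liouville theorems with constant coefficients.

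Exponential weights for sheaths come from [17, 21], and the blow-up method goes back to [7]. The counting of zeros in Lemma 3.1 adapts Gårding's argument for hyperbolic polynomials [4].

Section 2 states the results. Section 3 treats the linearized problem. Section 4 proves the formation of the sheath, and Section 5 deduces the quasi-neutral limit. The Appendix constructs analytic wall-free solutions.

**Notation.** Let $r(x)=\operatorname{dist}(x,\partial\Omega)$, and let $r_0>0$ be so small that $r$ is smooth on the collar $\{x\in\overline\Omega: r\le r_0\}$. On the collar, $\nu=-\nabla r$, $w=\xi\cdot\nu$, and $\pi(x)$ is the nearest boundary point. We write $\xi=(\xi_1,\xi')$. The product $p\cdot q$ on $\mathbb C^d$ is bilinear.

## 2 Main Results

**Definition 2.1.** A *solution* of (1.1)–(1.2) on $[0,T]$ is a pair satisfying these equations pointwise, where $f\in C^1([0,T]\times\overline\Omega\times\mathbb R^d)$ is nonnegative and compactly supported, and $\phi\in C([0,T];C^2(\overline\Omega))$.

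For $0\le\mu\in C^1_0(\mathbb R^d)$, $\lambda\in\mathbb C$ and $p\in\mathbb C^d$, set
$$H(\lambda,p)=(p\cdot p)\int\frac{\mu(\xi)}{(\lambda+p\cdot\xi)^2}\,d\xi$$
whenever $\operatorname{Re}(\lambda+p\cdot\xi)>0$ on $\operatorname{supp}\mu$.

**Definition 2.2.** Let $c>0$ and $0<c_0\le1$. We call $\mu$ *$(c,c_0)$-stable* if
$$\big|c+|k|^2-H(\lambda,ik)\big|\ge c_0(c+|k|^2)\qquad(\operatorname{Re}\lambda>0,\ k\in\mathbb R^d).$$

For $c=1$ this is the Penrose condition of [13].

### 2.1 Formation of the Sheath

Let $(F,\Phi)$ solve (1.1) on $[0,T]\times\overline\Omega\times\mathbb R^d$, with no boundary condition imposed. We assume the following, with positive constants $M,\sigma,c_0$.

- **(A1)** $F\ge0$, $\|F\|_{C^4}+\|\Phi\|_{C^4}\le M$, and $F=0$ for $|\xi|\ge M$.
- **(A2)** $F=0$ if $r(x)\le r_0$ and $w\le\sigma$.
- **(A3)** $F(t,x,\cdot)$ is $(-n_e'(\Phi(t,x)),c_0)$-stable for all $(t,x)$.

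We define the layer following [20]. For $x$ in the collar and $|s|\le\sigma^2/16$, put
$$F_s(t,x,\xi)=F\big(t,x,\xi+(\sqrt{w^2-2s}-w)\nu\big)\quad\text{if }w>\sigma/2,$$
and $F_s=0$ otherwise. This is the distribution of ions that have crossed a potential drop $s$. Put
$$V(t,x,s)=\int_0^s\Big\{\int F\Big(\frac{w}{\sqrt{w^2+2s'}}-1\Big)d\xi-n_e(\Phi+s')+n_e(\Phi)\Big\}ds'.$$
For $z\in\partial\Omega$, let $S(t,z,y)$, $y\ge0$, solve
$$\partial_yS=-\operatorname{sgn}(S)\sqrt{2V(t,z,S)},\qquad S(t,z,0)=(\phi_b-\Phi)(t,z).\tag{2.1}$$
Lemma 4.1 shows that $S$ is well defined when its initial value is small.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,r_0/4]$ and to $0$ on $[r_0/2,\infty)$. Set
$$\tilde S(t,x)=\chi(r(x))\,S(t,\pi(x),r(x)/\varepsilon),\qquad \phi_a=\Phi+\tilde S,\qquad f_a=F_{\tilde S},$$
with $(f_a,\phi_a)=(F,\Phi)$ outside the collar.

**Theorem 2.3.** *Let $0<T_1<T$. There are $\delta_0,\kappa_0>0$, depending only on $\Omega,n_e,T,T_1,M,\sigma,r_0,c_0$, with the following property. For every $M_b>0$ there are $\varepsilon_0,C_b>0$ such that, if $\varepsilon\le\varepsilon_0$, (A1)–(A3) hold, and*
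$$\|\phi_b\|_{C^4([0,T]\times\partial\Omega)}\le M_b,\qquad \delta:=\max_{[0,T]\times\partial\Omega}|\phi_b-\Phi|\le\delta_0,$$
*then (1.1)–(1.2) with $f_0=F(0)$ has a unique solution on $[0,T_1]$. It satisfies*
$$|f-f_a|+|\phi-\phi_a|+\varepsilon|\nabla(\phi-\phi_a)|\le C_b\Big(\varepsilon+\frac{\delta\varepsilon}{t+\varepsilon}\Big)e^{-\kappa_0r(x)/\varepsilon}.\tag{2.2}$$

Thus the sheath forms on the time scale $\varepsilon$, and the effect of the wall on the core is exponentially small. The theorem applies for as long as the wall-free solution satisfies the hypotheses. No smallness of $F$ or of its variation is required.

### 2.2 The Quasi-neutral Limit

The next theorem has hypotheses only on the data. We write $|h|_s=\sum_{k\in\mathbb Z^d}e^{s|k|}|\hat h(k)|$ for functions on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.

**Theorem 2.4.** *Let $0\le f_0\in C_0^\infty(\mathbb T^d\times\mathbb R^d)$, and assume one of the following.*

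*(a) $n_e(\phi)=1-\phi$.*

*(b) $n_e(\phi)=e^{-\phi}$ and $f_0=n_0(x)\mu_0(\xi-u_0(x))$, where $\int\mu_0=1$, $u_0$ is analytic, and $|n_0-1|_{s_0}\le1/10$ for some $s_0>0$.*

*Define $\Phi_0$ by $n_e(\Phi_0)=\int f_0\,d\xi$. Suppose that $f_0(x,\cdot)$ is $(-n_e'(\Phi_0(x)),c_0)$-stable for all $x\in\mathbb T^d$, and that $\xi\cdot\nu>0$ on $\operatorname{supp}f_0\cap(\partial\Omega\times\mathbb R^d)$.*

*Then there is $\delta_0>0$ with the following property. If $\phi_b\in C^4([0,1]\times\partial\Omega)$ and $|\phi_b(0,\cdot)-\Phi_0|<\delta_0$ on $\partial\Omega$, there is $T_0>0$ such that (1.1)–(1.2) has a unique solution $(f^\varepsilon,\phi^\varepsilon)$ on $[0,T_0]$ for all small $\varepsilon$. Moreover, as $\varepsilon\to0$:*

*(i) $(f^\varepsilon,\phi^\varepsilon)$ converges locally uniformly on $[0,T_0]\times\Omega\times\mathbb R^d$ to a solution $(F^0,\Phi^0)$ of (1.3) with $F^0(0)=f_0$. On $\partial\Omega$ this solution satisfies (1.4) strictly.*

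*(ii) Let $S^0$ solve (2.1) for $(F^0,\Phi^0)$. Locally uniformly in $t\in(0,T_0]$, $z\in\partial\Omega$, $y\ge0$ and $\xi$,*
$$\phi^\varepsilon(t,z-\varepsilon y\nu)\to\Phi^0(t,z)+S^0(t,z,y),\qquad f^\varepsilon(t,z-\varepsilon y\nu,\xi)\to F^0_{S^0(t,z,y)}(t,z,\xi).$$

Up to normalization, the limit in (ii) is the stationary sheath of [20] with far field $F^0(t,z,\cdot)$.

We add two remarks. First, admissible data are easy to find. Writing $\hat\mu(k)=\int\mu e^{-ik\cdot\xi}d\xi$, we have
$$H(\lambda,ik)=-|k|^2\int_0^\infty se^{-\lambda s}\hat\mu(sk)\,ds,\qquad\text{so}\quad|H(\lambda,ik)|\le C\|\mu\|_{W^{3,1}}.\tag{2.3}$$
Hence stability is an open condition. The same formula gives $|H|\le CL^{-2}$ for $f_0=L^{-d}\mu_0((\xi-u_0(x))/L)$. This $f_0$ is therefore admissible if $L$ is large and then $u_0\cdot\nu$ is large on $\partial\Omega$. The wall potential may be any small constant.

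Second, the results do not cover large potential drops, grazing ions, or equality in (1.4). The alternatives (a) and (b) serve only to supply wall-free solutions; Theorem 2.3 holds for every $n_e$.

## 3 The Linearized Problem

In this section $\mu$ is $(c,c_0)$-stable and $\vartheta\in[0,1]$. Define
$$Ku(\tau,y)=-\int_0^\infty\!\!\int\nabla u(\tau-s,y-s\xi)\cdot\nabla\mu(\xi)\,d\xi\,ds,\qquad L_\vartheta=-\Delta+c+\vartheta K.$$
Integration by parts in $\xi$ shows that $L_\vartheta$ multiplies $e^{\lambda\tau+p\cdot y}$ by
$$D_\vartheta(\lambda,p)=c-p\cdot p-\vartheta H(\lambda,p).$$
We shall use the outflow condition
$$\operatorname{supp}\mu\subset\{\xi_1\le-\sigma\}.\tag{3.1}$$

### 3.1 From the Penrose Condition to the Bohm Criterion

**Lemma 3.1.** *(i) If (3.1) holds, then $I:=\int\xi_1^{-2}\mu\,d\xi\le(1-c_0)c$.*

*(ii) Let $0\le b\le c_0\sqrt c/4$, $\operatorname{Re}\lambda\ge0$ and $b+\operatorname{Re}\lambda>0$. If $b>0$, assume (3.1). Then*
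$$|D_\vartheta(\lambda,-be_1+ik)|\ge\tfrac{c_0}2(c+|k|^2)\qquad(k\in\mathbb R^d).$$

*Proof.* The function $H$ is homogeneous of degree zero. For $k\ne0$ and $a>c$, we can rescale $(\lambda,k)$ so that $c+|k|^2=a$. The case $a=c$ follows by continuity, and $k=0$ is trivial. Therefore
$$|a-H(\lambda,p)|\ge c_0a\qquad(a\ge c,\ \operatorname{Re}\lambda>0)\tag{3.2}$$
for $p\in i\mathbb R^d$.

Assume (3.1). Taking $p=ie_1$ and $\lambda\downarrow0$ gives $|a-I|\ge c_0a$ for all $a\ge c$. This proves (i).

We next extend (3.2) to $p=(-\kappa,ik')$ with $\operatorname{Re}\kappa\ge0$ and $k'\in\mathbb R^{d-1}$. The function
$$\kappa\mapsto a-H(\lambda,(-\kappa,ik'))$$
is holomorphic near this closed half-plane and has no zero on the imaginary axis. It tends to $a-I\neq0$ as $|\kappa|\to\infty$, locally uniformly in $(\lambda,k')$. By the argument principle, its number of zeros is constant on the connected set $\{\operatorname{Re}\lambda>0\}\times\mathbb R^{d-1}$.

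At $(\lambda,k')=(1,0)$ we have $|1-\kappa\xi_1|\ge|\kappa||\xi_1|$, so $|H|\le I<a$. Hence there are no zeros. The maximum principle, applied to the reciprocal, now gives (3.2) in the half-plane.

Replacing $a$ by $a/\vartheta$ shows that $|a-\vartheta H|\ge c_0a$; this is trivial for $\vartheta=0$. For $p=-be_1+ik$,
$$D_\vartheta=(c+|k|^2-\vartheta H)-b^2+2ibk_1,\qquad b^2+2b|k|\le\tfrac{c_0}2(c+|k|^2).$$
This proves (ii) for $\operatorname{Re}\lambda>0$. The case $\operatorname{Re}\lambda=0<b$ follows by continuity. ∎

### 3.2 Liouville Theorems

**Lemma 3.2.** *Let $\gamma\ge0$, $0\le b\le c_0\sqrt c/4$ and $\gamma+b>0$. If $b>0$, assume (3.1). Suppose that $L_\vartheta u=0$ in distributions on $\mathbb R\times\mathcal O$, and that*
$$|u|+|\nabla u|\le C(1+|\tau|)e^{\gamma\tau-by_1}.$$
*Then $u=0$ in each of the following cases:*

*(i) $\mathcal O=\mathbb R^d$;*

*(ii) $\mathcal O=\{y_1>0\}$, $\gamma=0$, and $u=0$ on $y_1=0$.*

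*Proof.* (i) The function $v=e^{-\gamma\tau+by_1}u$ is tempered. After conjugation by this weight, the kernel of $K$ decays like $e^{-(\gamma+b\sigma)s}$. Thus
$$D_\vartheta(\gamma+i\alpha,-be_1+ik)\,\hat v(\alpha,k)=0,$$
with a smooth multiplier whose derivatives grow at most polynomially. By Lemma 3.1 the multiplier has no zeros, so $\hat v=0$.

(ii) By (3.1), $Ku$ at a point involves only larger values of $y_1$. Set
$$Y_0=\{v:e^{by_1/2}v\in L^2(\mathbb R_+)\},\qquad Y_2=\{v:e^{by_1/2}v\in H^2(\mathbb R_+),\ v(0)=0\}.$$
For $\omega=(\alpha,k')\in\mathbb R^d$, let $A_\vartheta(\omega):Y_2\to Y_0$ be the action of $L_\vartheta$ on functions $e^{i\alpha\tau+ik'\cdot y'}v(y_1)$. The shift $v\mapsto v(\cdot-s\xi_1)$ has norm at most $e^{-b\sigma s/2}$ on $Y_0$. Hence $A_\vartheta(\omega)$ is bounded and depends smoothly on $(\vartheta,\omega)$, with derivatives of polynomial growth.

We claim that it is invertible. Extend a given $q\in Y_0$ by zero. Lemma 3.1(ii), with $b/2$ in place of $b$, and the Fourier transform give a solution $v_1$ of the equation on the whole line, with $e^{by_1/2}v_1\in H^2(\mathbb R)$.

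The function $\kappa\mapsto D_\vartheta(i\alpha,(-\kappa,ik'))$ is holomorphic for $\operatorname{Re}\kappa>0$. It does not vanish on $\operatorname{Re}\kappa=b/2$, and it equals $-\kappa^2+O(1)$ at infinity in $\operatorname{Re}\kappa\ge b/2$. Its number of zeros in that half-plane is therefore independent of $\vartheta$. For $\vartheta=0$ there is exactly one.

Call this zero $\kappa_\vartheta$. Then $v_1-v_1(0)e^{-\kappa_\vartheta y_1}$ lies in $Y_2$ and is mapped to $q$. So every $A_\vartheta(\omega)$ is onto. Since $A_0(\omega)$ is bijective, the stability of the index of semi-Fredholm operators [16, Ch. IV, §5] proves the claim.

Finally, mollify $u$ in $(\tau,y')$. The equation then bounds $\partial_{y_1}^2u$ by $C(1+|\tau|)e^{-by_1}$. Thus $u$ is a polynomially bounded function of $(\tau,y')$ with values in $Y_2$, and its Fourier transform satisfies $A_\vartheta(\omega)\hat u=0$. As $A_\vartheta(\omega)^{-1}$ is smooth in $\omega$, we get $\hat u=0$. Removing the mollifier completes the proof. ∎

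## 4 Formation of the Sheath

This section proves Theorem 2.3. Constants $C$ depend only on the quantities listed there for $\delta_0$; in particular, they do not depend on $M_b$. Put
$$c_*=\min_{|s|\le M}(-n_e'(s)),\qquad \beta=c_0\sqrt{c_*}/4.$$

### 4.1 The Approximate Solution

Define the residuals
$$R_1=(\partial_t+\xi\cdot\nabla_x+\nabla\phi_a\cdot\nabla_\xi)f_a,\qquad R_2=\varepsilon^2\Delta\phi_a-\int f_a\,d\xi+n_e(\phi_a).$$

**Lemma 4.1.** *If $\delta$ is small, (2.1) has a unique solution. There is $\Lambda\ge1$, depending also on $M_b$, such that*
$$|\tilde S|+|f_a-F|\le C\delta e^{-\beta r/\varepsilon},\qquad \varepsilon|\nabla\tilde S|\le C(\delta+\Lambda\varepsilon)e^{-\beta r/\varepsilon},$$
$$|R_1|\le\Lambda e^{-\beta r/\varepsilon},\qquad |R_2|\le\Lambda\varepsilon e^{-\beta r/\varepsilon}.$$
*Moreover, $|\nabla_\xi(f_a-F)|\le C\delta$.*

*Proof.* We have $V=\partial_sV=0$ at $s=0$. By Lemma 3.1(i),
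$$\partial_s^2V(t,x,0)=-n_e'(\Phi)-\int w^{-2}F\,d\xi\ge c_0c_*\ge16\beta^2.$$
Hence $2V=s^2B(t,x,s)^2$ for small $|s|$. Here $B$ is bounded in $C^4$, $B\ge2\beta$ and $\partial_s(sB)\ge2\beta$. Equation (2.1) becomes $\partial_yS=-SB(t,z,S)$. It follows that
$$\partial_y^2S=\partial_sV(t,z,S),\qquad |S|+|\partial_yS|\le C\delta e^{-2\beta y}.$$
Differentiating the equation in the parameters shows that all derivatives of $S$ in $(t,z,y)$ of order at most two are $O((1+y)^2e^{-2\beta y})$. The constants in this and the following $O$-terms may depend on $M_b$.

By (A2), $F_s$ vanishes for $w\le3\sigma/4$. It is therefore bounded in $C^4$ as a function of $(t,x,\xi,s)$. The bounds on $\tilde S$ and $f_a-F$ follow.

For $R_1$, the chain rule gives
$$R_1=\big[(\partial_t+\xi\cdot\nabla_x+\nabla\Phi\cdot\nabla_\xi)F_s\big]_{s=\tilde S}+(\partial_t\tilde S+\xi\cdot\nabla\tilde S)\,\partial_sF_s+\nabla\tilde S\cdot\nabla_\xi F_s.$$
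The bracket vanishes at $s=0$, so it is $O(|\tilde S|)$. With $y=r/\varepsilon$, we have $\nabla\tilde S=-\varepsilon^{-1}\chi\,\partial_yS\,\nu+O(e^{-\beta y})$. The terms of order $1/\varepsilon$ cancel, because
$$(w\partial_s+\nu\cdot\nabla_\xi)F_s=0.$$
This proves the bound on $R_1$.

A change of the normal velocity gives $\int F_s\,d\xi=\int Fw(w^2+2s)^{-1/2}d\xi$. Since $(F,\Phi)$ solves (1.1), we obtain
$$R_2=\varepsilon^2\Delta\tilde S-\partial_sV(t,x,\tilde S)=\chi\,\partial_sV(t,\pi(x),S)-\partial_sV(t,x,\chi S)+O(\varepsilon e^{-\beta y}).$$
The difference on the right is $O(r|S|)=O(\varepsilon ye^{-2\beta y})$. ∎

### 4.2 Characteristics

Choose $r_1\le r_0/4$ such that
$$\frac{2r_1}\sigma\big(M+(M+2)^2\|\nabla\nu\|_\infty\big)\le\min\{\sigma/8,1/2\}.\tag{4.1}$$
Let $h$ be smooth, with $0\le h'\le1$, $h(r)=r$ for $r\le r_1/2$, and $h$ constant for $r\ge r_1$. Define
$$\theta(t,x)=\beta\Big(1-\frac t{2T}\Big)h(r(x)),\qquad m(t)=\Lambda\varepsilon+\frac{\delta}{1+t/\varepsilon}.$$
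Then
$$\tfrac\beta4\min\{r,r_1\}\le\theta\le\beta r,\qquad m(s)\le(1+|t-s|/\varepsilon)\,m(t).$$
For $\psi\in\mathcal X:=C([0,T];C^2(\overline\Omega))$, put
$$\|\psi\|=\max_{t,x}\frac{e^{\theta/\varepsilon}}{m}\big(|\psi|+\varepsilon|\nabla\psi|\big),\qquad \eta=(1+\|\psi\|)(\Lambda\varepsilon+\delta),\qquad\phi=\phi_a+\psi.$$
By Lemma 4.1,
$$|\phi-\Phi|+\varepsilon|\nabla(\phi-\Phi)|\le C\eta e^{-\theta/\varepsilon}.\tag{4.2}$$
Characteristics are the solutions of $\dot X=\Xi$, $\dot\Xi=\nabla\phi(s,X)$, followed as long as $X\in\overline\Omega$.

**Lemma 4.2.** *There are $\eta_0,c_1>0$ such that the following holds if $\eta\le\eta_0$. Suppose a characteristic lies in $\operatorname{supp}F(s_0)\cup\operatorname{supp}f_a(s_0)$ at time $s_0$. Then for $s\ge s_0$,*
$$|\Xi|\le M+2,\qquad \Xi\cdot\nu(X)\ge\sigma/2\ \text{ if }r(X)\le r_1,\qquad \frac d{ds}\theta(s,X(s))\le-c_1.$$

*Proof.* Let $s_1\ge s_0$ be the first time at which $r(X)\le r_1$. We claim that $|\Xi|\le M+1$ up to time $s_1$, and that $\Xi\cdot\nu\ge3\sigma/4$ at $s_1$. This is clear if $s_1=s_0$.

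Otherwise, the starting point lies within $C\eta$ of $\operatorname{supp}F(s_0)$. By (4.2), the force differs from $\nabla\Phi$ by at most $C\eta$ until time $s_1$. By Gronwall's inequality, the trajectory stays within $C\eta$ of a characteristic of $\Phi$ contained in $\operatorname{supp}F$. So (A1) and (A2) give the claim. The bound on $|\Xi|$ also holds if there is no such time $s_1$.

After time $s_1$, as long as $|\Xi|\le M+2$ and $\Xi\cdot\nu\ge\sigma/2$, the distance $r(X)$ decreases at a rate at least $\sigma/2$. This lasts at most $2r_1/\sigma$, and
$$\int|\nabla(\phi-\Phi)|\,ds\le\frac2\sigma\int_0^{r_1}\frac{C\eta}\varepsilon e^{-\beta r/(4\varepsilon)}dr\le C\eta.$$
Together with (4.1), this gives $|\Xi|\le M+3/2+C\eta$ and $\Xi\cdot\nu\ge5\sigma/8-C\eta$. For small $\eta_0$, the first two assertions follow by continuity.

Finally,
$$\frac{d\theta}{ds}=-\frac{\beta h}{2T}-\beta\Big(1-\frac s{2T}\Big)h'\,\Xi\cdot\nu.$$
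This is at most $-\beta\sigma/4$ if $r\le r_1/2$, and at most $-\beta r_1/(4T)$ otherwise. ∎

Assume from now on that $\eta\le\eta_0$. Define $f(t,x,\xi)=f_0(X(0),\Xi(0))$ if the backward characteristic from $(t,x,\xi)$ stays in $\overline\Omega$ down to time $0$. Set $f=0$ otherwise.

The characteristics issuing from $\operatorname{supp}f_0$ fill a compact set, outside which $f=0$. By Lemma 4.2 they meet $\partial\Omega$ only when leaving $\Omega$, and they do so transversally. Near each point of this set, the first formula for $f$ therefore applies. So $f$ is a $C^1$ solution of the Vlasov equation with the conditions in (1.2), and
$$\|\nabla_{x,\xi}f(t)\|_\infty\le C\exp\Big(C\int_0^t\|\nabla^2\phi\|_\infty\,ds\Big).\tag{4.3}$$

Put $g=f-f_a$, and let $t_-\ge0$ be the time at which the backward characteristic ends. If $t_->0$, then $\Xi\cdot\nu\le0$ at that time, so $g=0$ there. Hence $g=g_1+g_2$, where
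$$g_1=-\int_{t_-}^t(\nabla\psi\cdot\nabla_\xi f_a)(s,X,\Xi)\,ds,\qquad g_2=g(t_-,X(t_-),\Xi(t_-))-\int_{t_-}^tR_1\,ds.\tag{4.4}$$

Whenever one of these terms is nonzero at a time $s$, Lemma 4.2 gives $|\xi|\le M+2$ and
$$\theta(s,X(s))\ge\theta(t,x)+c_1(t-s).$$
The integrand of $g_1$ is thus bounded by
$$C\|\psi\|\,m(t)e^{-\theta(t,x)/\varepsilon}\;\frac1\varepsilon\Big(1+\frac{t-s}\varepsilon\Big)e^{-c_1(t-s)/\varepsilon}.\tag{4.5}$$
Similarly, Lemma 4.1 gives $|g_2|\le C(\delta e^{-c_1t/\varepsilon}+\Lambda\varepsilon)e^{-\theta/\varepsilon}$. We conclude that
$$|g_1|\le C\|\psi\|\,me^{-\theta/\varepsilon},\qquad |g_2|\le Cme^{-\theta/\varepsilon},\tag{4.6}$$
and that both functions vanish for $|\xi|>M+2$.

### 4.3 The A Priori Estimate

Fix a smooth $\zeta:\mathbb R\to[0,1]$ equal to $1$ for $t\le T_1$ and to $0$ for $t\ge(T_1+T)/2$. For $\vartheta\in[0,1]$, consider
$$\varepsilon^2\Delta\psi+n_e(\phi_a+\psi)-n_e(\phi_a)=\vartheta\Big(\zeta(t)\int g\,d\xi-R_2\Big),\qquad\psi|_{\partial\Omega}=0,\tag{4.7}$$
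where $g$ is constructed from $\psi$ as above. A solution with $\vartheta=1$ solves (1.1)–(1.2) on $[0,T_1]$. The cutoff $\zeta$ ensures that the blow-up limits below solve an equation for all times.

**Proposition 4.3.** *There is an integer $N$, independent of $M_b$, with $2(N+1)N^{-2}\le\eta_0$ and the following property. If $\Lambda\varepsilon\le N^{-2}$ and $\delta\le N^{-2}$, then (4.7) has no solution with $\|\psi\|=N$, for any $\vartheta\in[0,1]$.*

*Proof.* Suppose not. Then for every large $j$ there are admissible data with $\Lambda_j\varepsilon_j,\delta_j\le j^{-2}$, a parameter $\vartheta_j$, and a solution $\psi_j$ with $\|\psi_j\|=j$. Note that $\eta_j\to0$. We pass to subsequences without comment.

*Step 1: Rescaling.* Let the maximum defining $\|\psi_j\|$ be attained at $(t_j,x_j)\to(t_*,x_*)$. Put $a_j=j\,m_j(t_j)e^{-\theta(t_j,x_j)/\varepsilon_j}$. With $(t,x)=(t_j+\varepsilon_j\tau,x_j+\varepsilon_jy)$, define
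$$u_j(\tau,y)=\frac{\psi_j(t,x)}{a_j},\qquad G_j(\tau,y)=\frac{\vartheta_j\zeta(t)}{a_j}\int g_j(t,x,\xi)\,d\xi.$$
Extend both by zero for $t\notin[0,T]$. Then
$$|u_j(0,0)|+|\nabla u_j(0,0)|=1.\tag{4.8}$$

If $r(x_*)\le r_1$, rotate the coordinates so that $\nabla r(x_*)=e_1$. Set
$$\gamma=\frac{\beta h(r(x_*))}{2T},\qquad b=\beta\Big(1-\frac{t_*}{2T}\Big)h'(r(x_*)).$$
Then $\gamma+b>0$. By (4.6), we have $|u_j|+|\nabla u_j|\le W_j$ and $|G_j|\le CW_j$, where
$$W_j\to(1+|\tau|)e^{\gamma\tau-by_1}\quad\text{locally uniformly.}$$

The rescaled domains converge to a set $\mathcal O$. It is either $\mathbb R^d$ or, if $r(x_j)/\varepsilon_j$ stays bounded, a half-space $\{y_1>-\ell\}$. In the second case $\gamma=0$.

By (A1),
$$F_j(t_j,x_j,\cdot)\to\mu\ \text{ in }C^1,\qquad -n_e'(\Phi_j(t_j,x_j))\to c\ge c_*,\qquad\vartheta_j\zeta(t_j)\to\vartheta.$$
The profile $\mu$ is $(c,c_0)$-stable. It satisfies (3.1) if $b>0$, and $b\le c_0\sqrt c/4$. Equation (4.7) becomes
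$$\Delta u_j-(c+o(1))u_j=G_j+O(W_j/j),\tag{4.9}$$
with zero boundary values. The interior and boundary $W^{2,p}$ estimates [8, Ch. 9] show that the functions $\nabla u_j(\tau,\cdot)$ are locally Hölder continuous up to the boundary. The bounds are uniform in $j$ and in bounded $\tau$.

*Step 2: The limit equation.* We may assume that $u_j\to u$ and $\nabla u_j\to\nabla u$ weakly-$*$ in $L^\infty_{\rm loc}(\mathbb R\times\mathcal O)$. We claim that
$$G_j(\tau,y)\to\vartheta Ku(\tau,y)\qquad\text{for every }(\tau,y)\in\mathbb R\times\mathcal O.\tag{4.10}$$
If $t_*=T$, both sides vanish for large $j$. Assume $t_*<T$.

By (4.6), the contribution of $g_2$ is $O(1/j)$. In $g_1$, let $s$ now denote the rescaled backward time. By (4.5), the part $s>\bar s$ contributes $O(e^{-c_1\bar s/2})$, uniformly in $j$.

For $s\le\bar s$, the rescaled force is $O(\eta_j)$ by (4.2). The characteristics therefore converge uniformly to $(y-s\xi,\xi)$, and $\nabla_\xi f_a$ along them converges to $\nabla\mu(\xi)$. For $\xi\in\operatorname{supp}\mu$, these backward trajectories stay away from $\partial\mathcal O$, by (3.1). Using the Hölder bound, we see that this part of $G_j$ equals
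$$-\vartheta\int_0^{\bar s}\!\!\int\nabla u_j(\tau-s,y-s\xi)\cdot\nabla\mu(\xi)\,d\xi\,ds+o(1).$$
After the substitution $\xi\mapsto y-s\xi$, this is the pairing of $\nabla u_j$ with a fixed, compactly supported $L^1$ function. It therefore converges. Letting $\bar s\to\infty$ proves (4.10).

By (4.9) and (4.10), $L_\vartheta u=0$. The local Lipschitz bounds in $y$ give $u=0$ on $\partial\mathcal O$. Lemma 3.2 yields $u=0$.

*Step 3: Conclusion.* Now (4.10) shows that $G_j(0,\cdot)\to0$ pointwise and locally boundedly. By Step 1, $u_j(0,\cdot)$ converges locally in $C^1$, up to the boundary, to a function $v$ satisfying
$$\Delta v=cv,\qquad v|_{\partial\mathcal O}=0,\qquad|v|+|\nabla v|\le e^{-by_1}.$$
Lemma 3.2 with $\vartheta=0$, applied to $e^{\gamma\tau}v$, gives $v=0$. This contradicts (4.8). ∎

### 4.4 Solvability

*Proof of Theorem 2.3.* Take $\delta_0\le N^{-2}$ small enough for Lemma 4.1, and $\varepsilon_0=N^{-2}/\Lambda$. Fix $\varepsilon\le\varepsilon_0$. Constants $C_\varepsilon$ may depend on $\varepsilon$ and on the data.

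*A bound in $\mathcal X$.* We use the classical logarithmic estimate: if $\Delta v=q$ and $v|_{\partial\Omega}=0$, then
$$\|\nabla^2v\|_\infty\le C\big(1+\|q\|_\infty\log(e+\|q\|_{C^1})\big).$$
It follows by interpolating the Schauder estimate with the $W^{2,p}$ estimate, whose constant is $O(p)$.

Let $\psi$ solve (4.7) with $\|\psi\|\le N$. Then $\|\Delta\psi\|_\infty\le C_\varepsilon$ by (4.6). The logarithmic estimate and (4.3) give
$$\|\nabla^2\psi(t)\|_\infty\le C_\varepsilon\Big(1+\int_0^t\|\nabla^2\psi\|_\infty\,ds\Big).$$
So $\|\psi\|_{\mathcal X}<M_\varepsilon$ for some $M_\varepsilon$ independent of $\vartheta$ and $\psi$.

*Existence.* Let
$$\mathcal U=\{\psi\in\mathcal X:\|\psi\|<N,\ \|\psi\|_{\mathcal X}<M_\varepsilon\}.$$
Modify $n_e$ outside a bounded interval so that $-n_e'$ lies between two positive constants. By (4.2), this can be done without affecting (4.7) on $\overline{\mathcal U}$.

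For $\psi\in\overline{\mathcal U}$, compute the right side of (4.7) from $\psi$. Let $\mathcal T_\vartheta\psi$ be the unique solution of the resulting monotone Dirichlet problem.

By (4.3) and the Vlasov equation, these right sides are bounded in $C^1([0,T]\times\overline\Omega)$. The Schauder estimate bounds $\mathcal T_\vartheta\psi(t)$ in $C^{2,1/2}$. The maximum principle shows that it is uniformly Lipschitz in $t$ with values in $L^\infty$. Hence the image of $[0,1]\times\overline{\mathcal U}$ is relatively compact in $\mathcal X$.

For two potentials, integration along characteristics, as in (4.4), gives
$$\|(f^{(1)}-f^{(2)})(t)\|_\infty\le\|\nabla_\xi f^{(1)}\|_\infty\int_0^t\|\nabla(\phi^{(1)}-\phi^{(2)})\|_\infty\,ds.\tag{4.11}$$
Together with compactness, this shows that $(\vartheta,\psi)\mapsto\mathcal T_\vartheta\psi$ is continuous.

We have $\mathcal T_0=0$. By Proposition 4.3 and the bound in $\mathcal X$, no $\mathcal T_\vartheta$ has a fixed point on $\partial\mathcal U$. The Leray–Schauder degree therefore gives a fixed point of $\mathcal T_1$ in $\mathcal U$. It yields a solution on $[0,T_1]$.

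Since $\theta\ge\kappa_0r$ for some $\kappa_0>0$, the estimate (2.2) follows from $\|\psi\|<N$ and (4.6).

*Uniqueness.* Any two solutions satisfy (4.11). Since $n_e'<0$, the Poisson equation gives
$$\|\nabla(\phi^{(1)}-\phi^{(2)})(t)\|_\infty\le C\|(f^{(1)}-f^{(2)})(t)\|_\infty,$$
with $C$ depending on $\varepsilon$ and the two solutions. Gronwall's inequality shows that they coincide. ∎

## 5 The Quasi-neutral Limit

We use the following case of the main results of Han-Kwan and Rousset.

**Proposition 5.1** ([13, Theorems 1 and 2]). *Let $n_e(\phi)=1-\phi$. Let $f_0\in C_0^\infty(\mathbb T^d\times\mathbb R^d)$ be nonnegative, with $f_0(x,\cdot)$ $(1,c_0)$-stable for every $x$. For all sufficiently large integers $k$ and $l$, there is $T>0$ such that, for every $\varepsilon\in(0,1]$, the system (1.1) on $\mathbb T^d$ has a solution $(F^\varepsilon,\Phi^\varepsilon)$ on $[0,T]$ with datum $f_0$. The functions $(1+|\xi|^2)^lF^\varepsilon$ are bounded in $L^\infty(0,T;H^{2k-1}_{x,\xi})$, uniformly in $\varepsilon$. As $\varepsilon\to0$, $F^\varepsilon$ converges uniformly to a solution of (1.3).*

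*Proof of Theorem 2.4.* In case (a), take the solutions of Proposition 5.1 with $k$ and $l$ large. The operator $(1-\varepsilon^2\Delta)^{-1}$ is uniformly bounded on Sobolev spaces, so the forces and the velocity supports are uniformly bounded. Time derivatives are bounded by means of the equations. In case (b), take the solutions of Lemma A.1.

In both cases (A1) holds uniformly in $\varepsilon$, and $(F^\varepsilon,\Phi^\varepsilon)$ converges in $C^3$ to a solution $(F^0,\Phi^0)$ of (1.3).

The support of $F^\varepsilon(t)$ lies within $Ct$ of $\operatorname{supp}f_0$. By compactness, (A2) holds for suitable $\sigma$ and $r_0$ once $T$ is reduced. By (2.3), (A3) holds with $c_0/2$ in place of $c_0$ when $T$ and $\varepsilon$ are small. Fix such a $T\le1$, put $T_1=T/2$, and let $\delta_0$ be given by Theorem 2.3.

Suppose that $|\phi_b(0,\cdot)-\Phi_0|<\delta_0$. Choose $T_0\le T_1$ such that $|\phi_b-\Phi^\varepsilon|\le\delta_0$ on $[0,2T_0]\times\partial\Omega$ for small $\varepsilon$. Let $\zeta_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ for $t\le T_0$ and to $0$ for $t\ge2T_0$. Apply Theorem 2.3 with the boundary value
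$$\Phi^\varepsilon+\zeta_0(\phi_b-\Phi^\varepsilon).$$
This is allowed because $\delta_0$ does not depend on $M_b$. We obtain the solution on $[0,T_0]$, and it is unique by the argument of Section 4.4.

The convergence in (i) follows from (2.2) and Lemma 4.1. The strict form of (1.4) follows from Lemma 3.1(i). Finally, the solution of (2.1) depends continuously on $(F,\Phi)$, so (2.2) gives (ii). ∎

## Appendix A: Analytic Wall-free Solutions

We use the multi-fluid method of Grenier [9]; see also [12].

**Lemma A.1.** *In case (b) of Theorem 2.4, there is $T>0$ such that (1.1) on $\mathbb T^d$ has solutions $(F^\varepsilon,\Phi^\varepsilon)$ on $[0,T]$ with datum $f_0$, for all $\varepsilon\in(0,1]$. They satisfy (A1) uniformly and converge to a solution of (1.3) as $\varepsilon\to0$.*

*Proof.* Reduce $s_0$ so that $|u_0|_{s_0}<\infty$. For $\varepsilon\in[0,1]$, write the Poisson equation as
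$$\Phi=(1-\varepsilon^2\Delta)^{-1}\big(1-\rho+e^{-\Phi}-1+\Phi\big).$$
The norm $|\cdot|_s$ is an algebra norm, and $(1-\varepsilon^2\Delta)^{-1}$ has norm at most one for it. If $|\rho-1|_s\le1/5$, the right side is a contraction of the ball $\{|\Phi|_s\le1/4\}$. This defines $\Phi^\varepsilon[\rho]$, which is Lipschitz in $\rho$ uniformly in $\varepsilon$ and $s$.

For $v\in\operatorname{supp}\mu_0$, consider
$$\partial_t\rho_v+\nabla\cdot(\rho_vu_v)=0,\qquad\partial_tu_v+u_v\cdot\nabla u_v=\nabla\Phi^\varepsilon\Big[\int\rho_{v'}\,\mu_0(v')\,dv'\Big],$$
with initial data $(n_0,u_0+v)$. Use the norms $\sup_v|\cdot|_s$, $0<s\le s_0$. On the ball of radius $1/10$ about the data, this vector field is Lipschitz from level $s$ to level $s'<s$, with constant $C/(s-s')$.

The abstract Cauchy–Kovalevskaya theorem [18] gives a unique solution on an interval independent of $\varepsilon\in[0,1]$, with uniform analytic bounds. By the equations, every derivative of $\Phi^\varepsilon$ in $(t,x)$ is uniformly bounded.

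Let $F^\varepsilon$ be the transport of $f_0$ by the force $\nabla\Phi^\varepsilon$. It satisfies (A1) uniformly. By uniqueness for the linear transport equation, it equals
$$\int\rho_v\,\delta_{\xi=u_v}\,\mu_0(v)\,dv,$$
so $(F^\varepsilon,\Phi^\varepsilon)$ solves (1.1). Compactness and uniqueness for $\varepsilon=0$ give the convergence. ∎
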